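\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{lemmaA}{Lemma A1}
\newtheorem*{lemmaB}{Lemma A2}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{\bf Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Div}{{\rm div}\,}

\begin{document}

\title[Optimal propagation of chaos for critical interactions]{Propagation of chaos at the optimal rate for critical (form-bounded and logarithmic) interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $N$ diffusing particles on the torus whose interaction has singularities of critical order, we show that the relative entropy of $k$ particles with respect to the mean-field law is $O(k^2/N^2)$ on every bounded time interval. The result covers form-bounded kernels, the Keller--Segel model in its whole subcritical range, and the planar vortex model at every viscosity.
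\end{abstract}

\maketitle

\textbf{1.~}Let $\T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$. We study how fast the particle system
\begin{equation}\label{P}\tag{$P$}
dX^i_t=\frac1{N-1}\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt2\,dW^i_t,\qquad 1\le i\le N,
\end{equation}
approaches its mean-field limit
\begin{equation}\label{M}\tag{$M$}
\partial_t\rho=\Delta\rho-\Div(\rho\,K*\rho).
\end{equation}
The initial positions are independent, with a smooth density $\rho_0>0$. Let $f_t$ be the density of $(X^1_t,\dots,X^N_t)$ and $f^k_t$ that of the first $k$ particles. Write $\langle\,\cdot\,\rangle$ for the Lebesgue integral, $|x|$ for the distance to $0$, and
$$
H(g|q)=\langle g\log(g/q)\rangle,\qquad I(g|q)=\langle g|\nabla\log(g/q)|^2\rangle .
$$
Our aim is the estimate
\begin{equation}\label{star}\tag{$\star$}
H(f^k_t|\rho_t^{\otimes k})\le C_T\,\frac{k^2}{N^2},\qquad 1\le k\le N,\quad 0\le t\le T,
\end{equation}
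for kernels in any of the following three classes.

\smallskip

(F) $K\in L^2$ is form-bounded: there are $\delta,c<\infty$ and $0<\delta_+<8$ such that, for all $\varphi\in C^\infty(\T^d)$,
$$
\|K\varphi\|_2^2\le\delta\|\nabla\varphi\|_2^2+c\|\varphi\|_2^2,\qquad
\langle K\cdot\nabla\varphi^2\rangle\le\delta_+\|\nabla\varphi\|_2^2+c\|\varphi\|_2^2 .
$$

The first inequality implies the second with $\delta_+=2\sqrt\delta$, so every form-bounded kernel with $\delta<16$ is allowed. If $\Div K$ is bounded below, then $\delta$ is arbitrary. For $d\ge3$ the class contains all of $L^d$, and the kernels of small norm in weak $L^d$ or in the critical Morrey class with exponent above $2$. The singular set may be dense, and no symmetry is required.

\smallskip

(L) $K=-\nabla U$, where $U$ is even and smooth away from $0$, the function $U-\kappa\log|x|$ is smooth near $0$, and $-\infty<\kappa<2d$.

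This is the log gas, attractive if $\kappa>0$. For $d=2$ it includes the Coulomb gas at any temperature and the Keller--Segel model with sensitivity $2\pi\kappa<8\pi$.

\smallskip

(V) $K$ is odd, $\Div K=0$, and $|K(x)|\le C/|x|$.

The model example is any multiple of the Biot--Savart kernel on $\T^2$. After a change of time, \eqref{M} is then the Navier--Stokes vorticity equation with arbitrary viscosity.

\smallskip

The rate in \eqref{star} was discovered by Lacker \cite{L}, who proved it for kernels such as bounded or Lipschitz ones and showed that it is exact for a linear interaction. Han \cite{H} extended it to divergence-free $K\in L^p$, $p>d$. The closest earlier work is that of S.\,Wang \cite{W} on kernels in $W^{-1,\infty}$. For the vortex model it gives the rate $N^{-2}$ when the viscosity is large or the time is short. For any viscosity and any time, the estimate of Jabin and Z.\,Wang \cite{JW} gives $k/N$. The same order for the repulsive log gas follows from \cite{DG}.

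Less is known under attraction. Bresch, Jabin and Z.\,Wang \cite{BJW} obtained a rate $N^{-\theta}$, with some $\theta>0$, for the attractive log gas; see \cite{CRS} for estimates uniform in time at high temperature. On the whole plane, convergence of the Keller--Segel system without a rate is studied in \cite{FJ,T}. Square integrable kernels are treated, in other norms, in \cite{BDJ,DJ}. For form-bounded kernels, Kinzebulatov \cite{Ki} constructed the particle system under conditions that do not deteriorate with $N$. We know of no proof of \eqref{star} for an attractive kernel of critical order, for a general form-bounded kernel, or for the vortex model with small viscosity and large $T$.

The restrictions on the attraction are natural. If $\kappa>2d$, the free energy of the log gas is unbounded below, and the corresponding particle system in $\mathbb R^d$ collapses \cite{Ki}. By Hardy's inequality, $\kappa=2d$ corresponds to $\delta=16d^2/(d-2)^2$, which tends to $16$ as $d\to\infty$.

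Our use of form-boundedness in case (F) follows the treatment of a single diffusion by Kinzebulatov and Sem\"enov \cite{KiS}. They regularize the coefficients without changing their form-bounds, and use weighted quadratic form inequalities to absorb every singular term into the dissipation of a nonlinear energy estimate. Our proof rests on two estimates. The first, for $f$, shows that it is extremely unlikely for a positive fraction of the particles to crowd into a small set. The second, for the marginals $f^k$, with a weight depending on the positions of $k$ particles, shows that outside this event the kernel acts as if its form-bound were arbitrarily small. This removes the smallness condition from the entropy hierarchy of \cite{L,W}.

\medskip

\textbf{2.~}Let $K_n$ and $U_n$ be the convolutions of $K$ and $U$ with an even nonnegative mollifier at scale $1/n$. Put $w(x):=1\vee|x|^{-1}$. The following properties hold uniformly in $n$.

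In case (F), $K_n$ satisfies (F) with the same constants, being an average of translates of $K$. In cases (L) and (V), $|K_n|\le Cw$. In case (L), $U_n$ is bounded in the Sobolev space $W^{d/4,2}$, and for $\kappa\ge0$
\begin{equation}\label{U}
-C\le-U_n\le C+|\kappa|\log w,\qquad \Delta U_n\ge-C .
\end{equation}
For $\kappa<0$, \eqref{U} holds with $-U_n$ in place of $U_n$.

\begin{proposition}\label{prop}
Assume {\rm(F)}, {\rm(L)} or {\rm(V)}, and let $T>0$. Equation \eqref{M} has a unique bounded solution $\rho$ on $[0,T]$. The solutions $\rho_n$ corresponding to $K_n$ are bounded away from zero and bounded in every $C^m$, uniformly in $n$ and $t\le T$, and $\rho_n\to\rho$ uniformly.
\end{proposition}

The proof uses standard arguments and is given in Appendix A. We denote by $\PP_n$ the law on $C([0,T];(\T^d)^N)$ of the solution of \eqref{P} with kernel $K_n$.

\medskip

\textbf{3.~}Here are the main results. The constants $N_0$ and $C_T$ depend on $T$, $K$ and $\rho_0$.

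\begin{theorem}[Form-bounded kernels]\label{thm1}
Assume {\rm(F)}. For every $T>0$ there are $N_0$ and $C_T$ such that, for $N\ge N_0$:

{\rm(\textit{i})} $\PP_n$ converges to the law of a weak solution of \eqref{P}. It is unique in law among the weak solutions with $\int_0^T|K(X^i_t-X^j_t)|^2dt<\infty$ a.s.\ for all $i\ne j$.

{\rm(\textit{ii})} This solution satisfies \eqref{star}.
\end{theorem}

\begin{theorem}[Log gases and vortices]\label{thm2}
Assume {\rm(L)} or {\rm(V)}. For every $T>0$ there are $N_0$ and $C_T$ such that, for $N\ge N_0$:

{\rm(\textit{i})} $\{\PP_n\}$ is tight, and each limit point is the law of a weak solution of \eqref{P} with $\E\int_0^T|K(X^1_t-X^2_t)|dt<\infty$.

{\rm(\textit{ii})} Each limit point satisfies \eqref{star}.
\end{theorem}

By Pinsker's inequality, \eqref{star} gives $\|f^k_t-\rho_t^{\otimes k}\|_1\le Ck/N$. For $k=N$ it says that the entropy of the whole system stays bounded as $N\to\infty$.

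\begin{remark}
Point vortices of equal circulation do not collide (cf.\,\cite{O}). Indeed, their Hamiltonian is bounded below, is infinite at collisions, is conserved by the drift, and has bounded Laplacian away from collisions. So for the Biot--Savart kernel Theorem \ref{thm2} describes the unique strong solution. For the attractive log gas we make no claim of uniqueness. We do not treat the whole space, the value $\kappa=2d$, or uniformity in $T$.
\end{remark}

We prove \eqref{star} for $K_n$ and $\rho_n$, with constants independent of $n$, and drop the index $n$ until the last step. Thus $f$ is smooth, positive and symmetric. Constants $C,c>0$ do not depend on $n$, $N$, $k$ or $t\le T$, and $N$ is always large.

In cases (F) and (V) set $U:=0$. Define
\begin{gather*}
\tilde K(x,y):=K(x-y)-K*\rho(x),\\
\tilde U(x,y):=U(x-y)-U*\rho(x)-U*\rho(y)+\langle\rho\,U*\rho\rangle,\\
V_k:=\frac1{N-1}\sum_{i<j\le k}\tilde U(x_i,x_j),\qquad h_k:=\frac{f^ke^{V_k}}{\rho^{\otimes k}},\\
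H_k:=H(f^k|\rho^{\otimes k}),\qquad F_k:=\E\log h_k,\qquad I_k:=\E|\nabla\log h_k|^2,\qquad s:=\sqrt{H_3}+H_3 .
\end{gather*}
Expectations refer to the particles at time $t$. The entropies $H_k$ increase with $k$. In case (L), $F_k$ is a $k$-particle version of the modulated free energy of \cite{BJW}, written as in \cite{RS}. In the other cases $F_k=H_k$.

For $k<N$, let $g=g_k$ be the conditional density of $X^{k+1}$ given $\mathcal F_k:=\sigma(X^1,\dots,X^k)$, and let
$$
D_k^i:=\langle K(X^i-\cdot)(g-\rho)\rangle,\qquad i\le k.
$$
The two lemmas below carry the proof. The letter $\eta\in(0,\frac12]$ denotes a small constant. It will be decreased finitely many times and never depends on $\varepsilon$.

\begin{lemmaA}
There is $p>1$ such that $\|f_t\|_p\le e^{CN}$. Moreover, in case {\rm(F)},
\begin{equation}\label{A1F}
\int_0^T\langle|K(x_1-x_2)|^2f^p\rangle\,dt\le e^{CN},\qquad \int_0^TI(f|1)\,dt\le CN,
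\end{equation}
and in cases {\rm(L)} and {\rm(V)}, for $k\le\eta N$,
\begin{equation}\label{A1L}
\|f^k\|_4\le e^{CN},\qquad \E\langle|K(X^1-\cdot)|g_k\rangle^4\le e^{CN}.
\end{equation}
\end{lemmaA}

\begin{lemmaB}
For every $\varepsilon>0$ there is $M$ such that, for large $N$ and $1\le k\le\eta N$,
$$
k\,\E|D_k^1|^2\le\varepsilon I_{k+1}+Mk(H_{k+1}-H_k)+M\Bigl(\frac{k^2}{N^2}+\frac{k^2s}{N}\Bigr)+R_k(t),
$$
where $R_k\ge0$ and $\int_0^TR_k\,dt\le Ne^{-N}$.
\end{lemmaB}

Lemma A1 is assembled from known devices: the $L^p$ estimate of \cite{KoS} in the many-particle form of \cite{Ki}, and the bound on the partition function from \cite{CLMP}. Lemma A2 is the new step. In \cite{W} the coefficient of $I_{k+1}$ is determined by the size of $K$; here it is as small as we wish.

\section{Proofs of Lemmas A1 and A2}

\begin{proof}[Proof of Lemma A1]
We have $\partial_tf=\Delta f-\Div(Bf)$, where $B_i=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j)$.

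\smallskip

\noindent\textbf{Case (F).} Let $\psi>0$ be smooth on $(\T^d)^N$ and $i\ne j$. Let $\varphi(z)^2$ be the integral of $\psi^2|_{x_i=x_j+z}$ over all variables except $x_i$. The corresponding integral of $(\nabla_i+\nabla_j)\psi^2$ vanishes, so $\nabla\varphi^2$ is the integral of $\psi(\nabla_i-\nabla_j)\psi$. By the Cauchy--Schwarz inequality, $\|\nabla\varphi\|_2\le\frac12\|(\nabla_i-\nabla_j)\psi\|_2$. Hence (F) gives
\begin{equation}\label{pair}
\langle K(x_i-x_j)\cdot\nabla_i\psi^2\rangle=\langle K\cdot\nabla\varphi^2\rangle\le\frac{\delta_+}4\|(\nabla_i-\nabla_j)\psi\|_2^2+c\|\psi\|_2^2 .
\end{equation}
Since $\sum_{i\ne j}|a_i-a_j|^2\le2N\sum_i|a_i|^2$, it follows that
\begin{equation}\label{Bform}
\langle B\cdot\nabla\psi^2\rangle\le\frac{\delta_+}2\,\frac N{N-1}\|\nabla\psi\|_2^2+cN\|\psi\|_2^2 .
\end{equation}
Fix $1<p<8/\delta_+$ and take $\psi=f^{p/2}$. Then
$$
\frac d{dt}\|\psi\|_2^2=(p-1)\Bigl(-\frac4p\|\nabla\psi\|_2^2+\langle B\cdot\nabla\psi^2\rangle\Bigr).
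$$
By \eqref{Bform} and Gronwall's lemma, $\sup_t\|\psi\|_2^2+\int_0^T\|\nabla\psi\|_2^2dt\le e^{CN}$. Form-boundedness in the variable $x_1$ now gives the first bound in \eqref{A1F}.

For the second bound take $\psi=\sqrt f$. Use \eqref{Bform} in the identity
$$\frac d{dt}H(f|1)=-4\|\nabla\psi\|_2^2+\langle B\cdot\nabla\psi^2\rangle,$$
together with $H(f|1)\ge0$ and $H(f_0|1)\le CN$.

\smallskip

In the remaining cases we use that, by H\"older's inequality,
\begin{equation}\label{four}
\E\langle|K(X^1-\cdot)|g_k\rangle^4\le\|K\|_{4/3}^4\,\bigl\langle(f^{k+1})^4(f^k)^{-3}\bigr\rangle .
\end{equation}

\noindent\textbf{Case (V).} Here $\Div B=0$. By the maximum principle, $e^{-CN}\le f\le e^{CN}$. The marginals obey the same bounds, and the lemma follows.

\smallskip

\noindent\textbf{Case (L).} Now $B=-\nabla\mathcal H$ with $\mathcal H=\frac1{N-1}\sum_{i<j}U(x_i-x_j)$. We apply the maximum principle to the two equations
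$$
\partial_tf=\Delta f+\nabla\mathcal H\cdot\nabla f+(\Delta\mathcal H)f,\qquad \partial_t(fe^{\mathcal H})=(\Delta-\nabla\mathcal H\cdot\nabla)(fe^{\mathcal H}).
$$
Put $w_{ij}=w(x_i-x_j)$ and $\Pi=\prod_{i<j}w_{ij}^{\kappa/(N-1)}$. By \eqref{U},
$$
e^{-CN}\le f\le e^{CN}\Pi\quad(\kappa\ge0),\qquad e^{-CN}\Pi\le f\le e^{CN}\quad(\kappa<0).
$$
For $0<a<d$ and any $m\ge2$, H\"older's inequality gives
\begin{equation}\label{stars}
\Bigl\langle\prod_{i<j\le m}w_{ij}^{2a/m}\Bigr\rangle=\Bigl\langle\prod_{i\le m}\Bigl(\prod_{j\le m,\,j\ne i}w_{ij}^a\Bigr)^{1/m}\Bigr\rangle\le\langle w^a\rangle^{m-1}.
\end{equation}
As $w\ge1$, the bound persists for smaller exponents. Write $\Pi=\Pi_1\Pi_2\Pi_3$, where $\Pi_1$ contains the pairs with $i<j\le k$, $\Pi_2$ those with $i\le k<j$, and $\Pi_3$ the rest.

Let $\kappa\ge0$. Choose $p>1$ and $a<d$ with $p\kappa<2a$. Then \eqref{stars} yields $\|f\|_p\le e^{CN}$ and $\|\Pi_3\|_p\le e^{CN}$. Let $k\le2\eta N$ and $p'=p/(p-1)$. For fixed $x_1,\dots,x_k$, H\"older's inequality gives
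$$
\int\Pi_2^{p'}dx_{k+1}\cdots dx_N\le\langle w^{p'\kappa k/(N-1)}\rangle^{N-k}\le e^{CN}
$$
if $\eta$ is small. Hence $f^k\le e^{CN}\Pi_1$. By \eqref{stars} with $m=k$ and $a=1$, we get $\|f^k\|_4\le e^{CN}$ for small $\eta$. Together with $f^k\ge e^{-CN}$ and \eqref{four}, this proves \eqref{A1L}.

Let $\kappa<0$. Then $f^k\le e^{CN}$, and Jensen's inequality in $x_{k+1},\dots,x_N$ gives $f^k\ge e^{-CN}\Pi_1$. By \eqref{stars}, $\langle(f^k)^{-3}\rangle\le e^{CN}$ for $k\le\eta N$. We conclude again by \eqref{four}.
\end{proof}

We shall often use the following consequence of the Gibbs variational inequality. Suppose that $\Phi(x,y)$ has mean zero under $\rho\otimes\rho$ and that $\langle e^{c|\Phi|}\rho\otimes\rho\rangle\le C$. Then $\lambda|\E\Phi(X^1,X^2)|\le H_2+C\lambda^2$ for $0<\lambda\le c/2$. Optimizing in $\lambda$ gives
\begin{equation}\label{gibbs}
|\E\Phi(X^1,X^2)|\le Cs .
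\end{equation}

\begin{proof}[Proof of Lemma A2]
Fix $k\le\eta N$. Introduce the $\mathcal F_k$-measurable weight
$$
q:=\frac{\rho e^{-\xi}}{\langle\rho e^{-\xi}\rangle},\qquad \xi(y):=\frac1{N-1}\sum_{j\le k}\tilde U(y,X^j).
$$
In cases (F) and (V), $q=\rho$. Write $\|\varphi\|_{(q)}^2=\langle|\varphi|^2q\rangle$, and set
$$
J:=I(g|q),\qquad \mathfrak h:=\langle(\sqrt g-\sqrt q)^2\rangle\le2,\qquad \zeta:=\|\xi\|_4^2 .
$$
We have $\nabla_{k+1}\log h_{k+1}=\nabla\log(g/q)$. By symmetry and the chain rule for entropy,
\begin{equation}\label{chain}
\E J=\frac{I_{k+1}}{k+1},\qquad \E H(g|\rho)=H_{k+1}-H_k .
\end{equation}

The first claim is a weighted version of multiplicative form-boundedness \cite{S}.

\begin{claim}\label{c1}
For all $x\in\T^d$ and all smooth $\varphi$,
$$
\langle|K(x-\cdot)|\varphi^2q\rangle\le C\|\varphi\|_{(q)}\bigl(\|\varphi\|_{(q)}+\|\nabla\varphi\|_{(q)}\bigr).
$$
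In cases {\rm(L)} and {\rm(V)} we also have, for small $r>0$ and $\mathcal B=\{|y|<2r\}$,
\begin{equation}\label{local}
\langle|K(x-\cdot)|g\rangle^2\le Cr^{-2}+C\langle\mathbf 1_{\mathcal B}(x-\cdot)g\rangle\,I(g|q).
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{c1}]
In case (F), $\rho$ is bounded above and below, so
\begin{equation}\label{wF}
\langle|K(x-\cdot)|^2\varphi^2\rho\rangle\le C\bigl(\|\varphi\|_{(\rho)}^2+\|\nabla\varphi\|_{(\rho)}^2\bigr).
\end{equation}
The claim follows by the Cauchy--Schwarz inequality.

In the other cases let $\Theta:=\sup_x\langle w(x-\cdot)\varphi^2q\rangle<\infty$. Take a vector field $\omega$ that equals $y/|y|$ near $0$ and is smooth elsewhere. Then $w\le\Div\omega+C$. Integrating by parts,
$$
\Theta\le C\|\varphi\|_{(q)}^2+C\|\varphi\|_{(q)}\|\nabla\varphi\|_{(q)}+C\langle|\nabla\log q|\varphi^2q\rangle .
$$
Since $|\nabla\log q|\le C+\frac CN\sum_{j\le k}w(\cdot-X^j)$, the last term is at most $C\|\varphi\|_{(q)}^2+C\eta\Theta$. For small $\eta$ we absorb $C\eta\Theta$ into the left side. As $|K|\le Cw$, the first assertion follows.

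For \eqref{local}, let $0\le\chi\le1$ be smooth, supported in $\mathcal B$, equal to $1$ on $\{|y|<r\}$, with $|\nabla\chi|\le C/r$. Apply the first assertion to $\varphi=\chi(x-\cdot)\sqrt{g/q}$, and use $|K|(1-\chi^2)\le C/r$.
\end{proof}

\begin{claim}\label{c2}
We have
$$
\langle(\sqrt q-\sqrt\rho)^2\rangle+|\langle K(X^1-\cdot)(q-\rho)\rangle|^2\le C\zeta,\qquad \E\zeta\le C\,\frac{k+k^2s}{N^2}.
$$
\end{claim}

\begin{proof}[Proof of Claim \ref{c2}]
Only case (L) needs a proof. By \eqref{U} and H\"older's inequality,
$$\langle e^{12|\xi|}\rangle\le C\langle w^{12|\kappa|k/(N-1)}\rangle\le C$$
for small $\eta$. Therefore $\|e^{-\xi}-1\|_3\le\|\xi\|_4\|e^{|\xi|}\|_{12}\le C\|\xi\|_4$. Since $\langle\rho\xi\rangle=0$, Jensen's inequality gives $\langle\rho e^{-\xi}\rangle\ge1$. It follows that $\|q-\rho\|_3\le C\|\xi\|_4$. As $\|K\|_{3/2}\le C$, this proves the first bound.

For the second, use the embedding $W^{d/4,2}\subset L^4$. The scalar product $\Phi(x,x')$ of $\tilde U(\cdot,x)$ and $\tilde U(\cdot,x')$ in $W^{d/4,2}$ is bounded and has mean zero under $\rho\otimes\rho$. Expanding the square of the norm of $\xi$ and using \eqref{gibbs},
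$$
\E\zeta\le CN^{-2}\bigl(k+k^2|\E\Phi(X^1,X^2)|\bigr)\le CN^{-2}(k+k^2s).\qedhere
$$
\end{proof}

The next claim is useful when $g$ is close to $q$.

\begin{claim}\label{c3}
$|\langle K(X^1-\cdot)(g-q)\rangle|^2\le C\bigl(\mathfrak h+\sqrt{\mathfrak hJ}+\mathfrak hJ\bigr)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c3}]
Let $\varphi=\sqrt{g/q}-1$. Then $g-q=(2\varphi+\varphi^2)q$, $\|\varphi\|_{(q)}^2=\mathfrak h$ and $\|\nabla\varphi\|_{(q)}^2=J/4$. By Claim \ref{c1},
$$
\langle|K(X^1-\cdot)|q\rangle\le C,\qquad \Theta_1:=\langle|K(X^1-\cdot)|\varphi^2q\rangle\le C(\mathfrak h+\sqrt{\mathfrak hJ}).
$$
By the Cauchy--Schwarz inequality, the left side of the claim is at most $C(\Theta_1+\Theta_1^2)$. It remains to use $\mathfrak h\le2$.
\end{proof}

When $g$ is far from $q$, we use the absence of crowding.

\begin{claim}\label{c4}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that, for large $N$,
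$$
\langle|K(X^1-\cdot)|g\rangle^2\le C\varepsilon J+C_\varepsilon+Y,\qquad Y\ge0,\quad\int_0^T\E Y\,dt\le e^{-N}.
$$
Here $C$ does not depend on $\varepsilon$.
\end{claim}

\begin{proof}[Proof of Claim \ref{c4}]
For a Borel set $\mathcal B\subset\T^d$ of measure $|\mathcal B|$, put
$$
\nu:=\frac1{N-k}\sum_{j>k}\mathbf 1_{\mathcal B}(X^1-X^j),\qquad
\mathcal C:=\bigl\{x:\ \#\{j\ge3:x_1-x_j\in\mathcal B\}\ge\varepsilon N/4\bigr\}.
$$
For fixed $x_1,x_2$, the section of $\mathcal C$ has measure at most $2^N|\mathcal B|^{\varepsilon N/4}$. Let $\Psi=|K(x_1-x_2)|^2$ in case (F), and $\Psi=1$ otherwise. H\"older's inequality for the measure $\Psi\,dx\,dt$ and Lemma A1 give
\begin{equation}\label{crowd}
\int_0^T\langle\Psi\mathbf 1_{\mathcal C}f\rangle\,dt\le e^{CN}|\mathcal B|^{\varepsilon N/(4p')}.
\end{equation}
Suppose $\nu>\varepsilon$ and $N\ge4/\varepsilon$. Since $k\le N/2$, at least $\varepsilon N/4$ indices $j\notin\{1,k+1\}$ then satisfy $X^1-X^j\in\mathcal B$. Thus, after exchanging the labels $2$ and $k+1$, the event $\{\nu>\varepsilon\}$ is contained in $\mathcal C$.

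\smallskip

\noindent\textbf{Case (F).} Take $\mathcal B=\{|K|>\Lambda\}$, so that $|\mathcal B|\le C\Lambda^{-2}$. Put
$$Q:=\frac1{N-k}\sum_{j>k}|K(X^1-X^j)|^2.$$
By symmetry and the Cauchy--Schwarz inequality in $j$,
$$
\langle(|K|\mathbf 1_{\mathcal B})(X^1-\cdot)g\rangle=\E\Bigl[\frac1{N-k}\sum_{j>k}(|K|\mathbf 1_{\mathcal B})(X^1-X^j)\Big|\mathcal F_k\Bigr]\le\E[\sqrt{\nu Q}\,|\mathcal F_k].
$$
Hence
$$
\langle|K(X^1-\cdot)|g\rangle^2\le2\Lambda^2+2\varepsilon\E[Q|\mathcal F_k]+Y,\qquad Y:=2\E[Q\mathbf 1_{\nu>\varepsilon}|\mathcal F_k].
$$
By \eqref{wF}, $\E[Q|\mathcal F_k]=\langle|K(X^1-\cdot)|^2g\rangle\le C(1+J)$. By symmetry,
$$\E Y=2\E\bigl[|K(X^1-X^{k+1})|^2\mathbf 1_{\nu>\varepsilon}\bigr]\le2\langle\Psi\mathbf 1_{\mathcal C}f\rangle.$$
In view of \eqref{crowd}, it suffices to take $\Lambda=\Lambda(\varepsilon)$ large.

\smallskip

\noindent\textbf{Cases (L) and (V).} Take $\mathcal B=\{|y|<2r\}$ and $G:=\langle\mathbf 1_{\mathcal B}(X^1-\cdot)g\rangle$. By \eqref{local}, the asserted inequality holds with $C_\varepsilon=Cr^{-2}$ and
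$$Y:=\mathbf 1_{G>2\varepsilon}\langle|K(X^1-\cdot)|g\rangle^2.$$
Since $G=\E[\nu|\mathcal F_k]\le\varepsilon+\PP(\nu>\varepsilon|\mathcal F_k)$, we have $\PP(G>2\varepsilon)\le\varepsilon^{-1}\langle\mathbf 1_{\mathcal C}f\rangle$. By \eqref{A1L},
$$\E Y\le e^{CN}\varepsilon^{-1/2}\langle\mathbf 1_{\mathcal C}f\rangle^{1/2}.$$
In view of \eqref{crowd}, it suffices to take $r=r(\varepsilon)$ small.
\end{proof}

We now combine the claims. If $\mathfrak h\le\varepsilon$, Claims \ref{c2} and \ref{c3} give
$$|D_k^1|^2\le C\varepsilon J+C_\varepsilon\mathfrak h+C\zeta.$$
If $\mathfrak h>\varepsilon$, then $1\le\mathfrak h/\varepsilon$, and Claim \ref{c4} gives
$$
|D_k^1|^2\le2\langle|K(X^1-\cdot)|g\rangle^2+C\le C\varepsilon J+C_\varepsilon\mathfrak h+2Y .
$$
The squared Hellinger distance is bounded by the relative entropy, so $\mathfrak h\le2H(g|\rho)+C\zeta$ by Claim \ref{c2}. Thus, in both cases,
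$$
|D_k^1|^2\le C\varepsilon J+C_\varepsilon\bigl(H(g|\rho)+\zeta\bigr)+2Y .
$$
Take expectations, multiply by $k$, and use \eqref{chain} and Claim \ref{c2}. With $R_k:=2k\E Y$, and $C\varepsilon$ renamed $\varepsilon$, this is Lemma A2.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We follow the hierarchy method of \cite{L,W}. As in \cite{L}, we first estimate a marginal of low order and then feed the result back. Put
$$
v:=K*\rho-\nabla\log\rho,\qquad A_i:=\frac1{N-1}\sum_{j\le k,\,j\ne i}\tilde K(x_i,x_j)+\nabla_iV_k .
$$
In case (L), $\nabla_x\tilde U=-\tilde K$, so $A_i=0$.

\begin{lemma}\label{l1}
For $1\le k\le N$,
$$
F_k'+I_k=S_k+\frac{N-k}{N-1}\sum_{i\le k}\E\bigl[D_k^i\cdot\nabla_i\log h_k\bigr],
$$
where the last term is absent if $k=N$, and
$$
S_k:=\E\Bigl[\Bigl(\partial_t+\sum_{i\le k}v(X^i)\cdot\nabla_i\Bigr)V_k\Bigr]+\sum_{i\le k}\E\bigl[A_i\cdot\nabla_i\log h_k\bigr].
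$$
\end{lemma}

\begin{proof}
Integrate the equation for $f$ over $x_{k+1},\dots,x_N$. This gives $\partial_tf^k+\Div(f^ku)=0$ with
$$
u_i=v(x_i)+A_i-\nabla_i\log h_k+\tfrac{N-k}{N-1}D_k^i .
$$
Therefore
$$
F_k'=\E[u\cdot\nabla\log h_k]+\E\Bigl[\partial_tV_k-\sum_{i\le k}\partial_t\log\rho(X^i)\Bigr].
$$
Equation \eqref{M} reads $\partial_t\log\rho=-\Div v-v\cdot\nabla\log\rho$. So an integration by parts gives
$$
\E[v(X^i)\cdot\nabla_i\log h_k]=\E\bigl[v(X^i)\cdot\nabla_iV_k+\partial_t\log\rho(X^i)\bigr].
$$
Substituting this into the previous identity proves the lemma.
\end{proof}

\begin{lemma}\label{l2}
For all $k\le N$, $|F_k-H_k|\le Ck^2s/N$. In cases {\rm(L)} and {\rm(V)}, also $|S_k|\le Ck^2s/N$. In case {\rm(F)},
$$
S_k\le\frac{I_k}4+C\Bigl(\frac{k^2}{N^2}+\frac{k^2s}N\Bigr)\quad(k\le\eta N),\qquad S_N\le I_N+C(1+Ns+NI_3).
$$
\end{lemma}

\begin{proof}
We have $F_k-H_k=\frac{k(k-1)}{2(N-1)}\E\tilde U(X^1,X^2)$, and \eqref{gibbs} applies to $\tilde U$ by \eqref{U}.

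In cases (L) and (V), $S_k=\frac{k(k-1)}{2(N-1)}\E\Phi(X^1,X^2)$, where, respectively,
\begin{align*}
\Phi&=\bigl(\partial_t+v(x)\cdot\nabla_x+v(y)\cdot\nabla_y\bigr)\tilde U(x,y),\\
\Phi&=-\tilde K(x,y)\cdot\nabla\log\rho(x)-\tilde K(y,x)\cdot\nabla\log\rho(y).
\end{align*}
The second formula uses $\Div_x\tilde K=0$. Both functions have mean zero under $\rho\otimes\rho$; for the first, differentiate $\langle\tilde U\,\rho\otimes\rho\rangle=0$ in time. Both are also bounded, as in \cite{JW,BJW}. Indeed, $K$ is odd, so the only singular term is $K(x-y)\cdot(a(x)-a(y))$, with $a=-v$ or $a=-\nabla\log\rho$ Lipschitz. Now apply \eqref{gibbs}.

In case (F), $\nabla_1\log h_j=\E[\nabla_1\log h_k|\mathcal F_j]$ for $j\le k$. Hence
\begin{equation}\label{mono}
I_j/j\le I_k/k,\qquad j\le k .
\end{equation}
Write $\tilde K_{1j}=\tilde K(X^1,X^j)$. By \eqref{wF}, $\E|\tilde K_{12}|^2\le C(1+I_2)$.

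Next, write $h_3=1+2\varphi+\varphi^2$ with $\varphi=\sqrt{h_3}-1$. Under $\rho^{\otimes3}$, the product $\tilde K_{12}\cdot\tilde K_{13}$ has mean zero and bounded $L^2$ norm, while $\varphi$ and $\nabla\varphi$ have squared $L^2$ norms at most $H_3$ and $I_3$. We estimate the term with $\varphi$ by the Cauchy--Schwarz inequality and the term with $\varphi^2$ by \eqref{wF}. This gives
$$|\E\tilde K_{12}\cdot\tilde K_{13}|\le C(s+I_3).$$
Consequently, for $k\ge2$,
$$
k\,\E|A_1|^2\le\frac C{N^2}\Bigl(k^2(1+I_2)+k^2(k-2)(s+I_3)\Bigr),
$$
and $A_1=0$ for $k=1$. Finally, $S_k\le I_k/8+2k\E|A_1|^2$. For $k=N$ this is the asserted bound, since $I_2\le I_3$. For $k\le\eta N$, \eqref{mono} bounds the terms with $I_2$ and $I_3$ by $C\eta^2I_k\le I_k/8$.
\end{proof}

The value of $\eta$ is now fixed. Put
$$
\ell:=\lfloor\eta N/3\rfloor,\qquad H_*:=\sup_{t\le T}H_N,\qquad s_*:=\sup_{t\le T}s\le1+2H_* .
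$$
By Jensen's inequality, $H(f|1)\le p'\log\|f\|_p$. So Lemma A1 gives $H_*\le CN$.

\begin{lemma}\label{l3}
For $1\le m\le\ell/2$,
$$
\sup_{t\le T}H_m\le C\Bigl(\frac{m^2}{N^2}+\frac{m^2s_*}N+\frac Nm(1+H_*)e^{-cN/m}\Bigr).
$$
For $m=3$, the integral $\int_0^TI_3\,dt$ obeys the same bound.
\end{lemma}

\begin{proof}
$(\mathbf a)$ There is $C_1$ such that $\int_0^TI_{2\ell}\,dt\le e^{C_1N}$. In case (F), this follows from $I_{2\ell}\le I_N\le2I(f|1)+CN$ and \eqref{A1F}. In cases (L) and (V), Lemma \ref{l1} gives
$$F_k'+I_k/2\le S_k+k\E|D_k^1|^2/2.$$
We integrate this for $k=2\ell$, using $F_k(0)=0$, Lemma \ref{l2}, \eqref{A1L} and $H_*\le CN$.

\smallskip

$(\mathbf b)$ Fix $\varepsilon\le1/8$, independent of $N$, so small that $(2\varepsilon)^\ell e^{C_1N}\le1$ for large $N$. The last term in Lemma \ref{l1} is at most $I_k/4+k\E|D_k^1|^2$. By Lemmas \ref{l2} and A2, there is $M$ such that, for $k<2\ell$,
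\begin{equation}\label{hier}\tag{$\bullet$}
F_k'+\frac{I_k}2\le\varepsilon I_{k+1}+Mk(H_{k+1}-H_k)+M\Bigl(\frac{k^2}{N^2}+\frac{k^2s_*}N\Bigr)+R_k .
\end{equation}
Integrate over $[0,T]$ and use $F_k(T)\ge-CNs_*$. This gives
$$\int_0^TI_k\,dt\le2\varepsilon\int_0^TI_{k+1}\,dt+CN(1+H_*).$$
Iterating from $k=2\ell-1$ down to $k=\ell$ and using $(\mathbf a)$, we obtain
\begin{equation}\label{top}
\int_0^TI_\ell\,dt\le CN(1+H_*).
\end{equation}

$(\mathbf c)$ Define
$$
\theta(t):=1-\frac{e^{M(t-T)}}{2m},\qquad Z:=\sum_{k<\ell}\theta^kF_k .
$$
Then $\theta'=-M(1-\theta)$ and $c/m\le1-\theta\le1/(2m)$. Multiply \eqref{hier} by $\theta^k$, sum over $k<\ell$, and write $F_k=H_k+(F_k-H_k)$ in the term containing $\theta'$. In the resulting bound for $Z'$, the coefficient of $H_k$, $k<\ell$, is
$$
M\theta^{k-1}\bigl(-k(1-\theta)+(k-1)-k\theta\bigr)=-M\theta^{k-1}\le0 .
$$
The coefficient of $I_k$ is at most $-\theta^k/2+\varepsilon\theta^{k-1}\le-\theta^k/4$. Also,
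$$\sum_kk^2\theta^k+|\theta'|\sum_kk^3\theta^{k-1}\le Cm^3,\qquad \theta^{\ell-1}\le Ce^{-cN/m}.$$
With Lemma \ref{l2}, we arrive at
$$
Z'+\frac14\sum_{k<\ell}\theta^kI_k\le Cm^3\Bigl(\frac1{N^2}+\frac{s_*}N\Bigr)+Ce^{-cN/m}(I_\ell+NH_*)+\sum_{k<\ell}R_k .
$$
Integrate in time, using $Z(0)=0$, \eqref{top} and $\sum_k\int_0^TR_k\,dt\le N^2e^{-N}$.

It remains to bound $Z$ from below. For $m\le k<2m$ we have $\theta^k\ge1/4$ and $H_k\ge H_m$. So Lemma \ref{l2} gives $Z\ge mH_m/4-Cm^3s_*/N$. Dividing by $m$ proves the first assertion. For $m=3$ we have $\theta^3\ge1/4$, which gives the second.
\end{proof}

\begin{lemma}\label{l4}
The estimate \eqref{star} holds for $K_n$ and $\rho_n$, with $N_0$ and $C_T$ independent of $n$.
\end{lemma}

\begin{proof}
Let $a:=\sup_{t\le T}H_3<\infty$. Lemma \ref{l3} with $m=3$ and $H_*\le CN$ give
$$
a+\int_0^TI_3\,dt\le\frac C{N^2}+\frac CN(\sqrt a+a).
$$
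For large $N$ it follows that $a+\int_0^TI_3\,dt\le CN^{-2}$. In particular, $s_*\le C/N$.

Now Lemmas \ref{l1} and \ref{l2} with $k=N$ give $F_N\le C$ and $|F_N-H_N|\le C$. Hence $H_*\le C$.

We return to Lemma \ref{l3} with these bounds on $s_*$ and $H_*$. Since $ze^{-cz}\le Cz^{-2}$ for $z>0$, we get $H_m\le Cm^2/N^2$ for $m\le\ell/2$. For $m>\ell/2$ the same bound follows from $H_m\le H_*\le C$.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{thm1} and \ref{thm2}]
Fix $N\ge N_0$ and restore the index $n$. Let $\E_n$ be the expectation under $\PP_n$. Put $\gamma=2$ in case (F) and $\gamma=5/4$ otherwise. Then
\begin{equation}\label{ui}
\sup_{n,n'}\E_n\int_0^T|K_{n'}(X^1_t-X^2_t)|^\gamma dt<\infty .
\end{equation}
In case (F) this follows from form-boundedness and the second bound in \eqref{A1F}. In the other cases it follows from \eqref{A1L} with $k=2$ and $\sup_{n'}\|K_{n'}\|_{5/3}<\infty$.

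By \eqref{ui} with $n'=n$, the laws $\PP_n$ are tight. Let $\PP$ be a limit point. By Lemma A1, the time marginals of $\PP_n$, and hence those of $\PP$, have densities bounded in $L^p$. The law $\PP$ also inherits \eqref{ui}, and by Fatou's lemma the bound holds under $\PP$ with $K$ in place of $K_{n'}$.

Since $K_n\to K$ in $L^1$, the $L^p$ bound on the densities and the uniform integrability provided by \eqref{ui} give
$$
\E_n\int_0^T|K_n-K_{n'}|(X^1_t-X^2_t)\,dt\to0,\qquad \E\int_0^T|K-K_{n'}|(X^1_t-X^2_t)\,dt\to0
$$
as $n,n'\to\infty$. We may therefore replace the kernel by the continuous kernel $K_{n'}$, pass to the limit in the martingale problem, and then let $n'\to\infty$. Thus $\PP$ is the law of a weak solution of \eqref{P}.

Relative entropy is jointly lower semicontinuous under weak convergence. So \eqref{star} for $\PP$ follows from Lemma \ref{l4} and Proposition \ref{prop}.

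Finally, two weak solutions of an equation with additive Brownian noise have the same law if they have the same initial law and the drift is a.s.\ square integrable in time along each of them \cite[Proposition 5.3.10]{KaS}. In case (F) this applies to every limit point, which gives Theorem \ref{thm1}(\textit{i}).
\end{proof}

\appendix

\section{}

We prove Proposition \ref{prop}. For the smooth kernel $K_n$, equation \eqref{M} has a global smooth positive solution. We drop the index $n$ and establish bounds uniform in it.

\smallskip

1) It suffices to bound $\|K*\rho\|_\infty$. Indeed, Duhamel's formula gives
$$
\|\rho_t\|_{C^m}\le\|\rho_0\|_{C^m}+C\int_0^t(t-\tau)^{-1/2}\|\rho_\tau K*\rho_\tau\|_{C^m}\,d\tau .
$$
The singular Gronwall lemma first bounds $\|\rho\|_\infty$. It then bounds every $\|\rho\|_{C^m}$, because
$$\|\rho K*\rho\|_{C^m}\le C\|K\|_1\|\rho\|_\infty\|\rho\|_{C^m}.$$
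Thus $\Div(K*\rho)$ is bounded, and the maximum principle bounds $\rho$ from below. The Arzel\`a--Ascoli theorem yields a solution for the original kernel. The same Duhamel estimate with $m=0$, applied to a difference of solutions, gives uniqueness and hence convergence of the whole sequence.

\smallskip

2) In case (V), and in case (L) with $\kappa<0$, we have $\Div(K*\rho)\ge-C$. The maximum principle bounds $\rho$, and therefore $K*\rho$.

\smallskip

3) In the remaining cases it suffices to bound $\int_0^T\|K*\rho\|_\infty^2dt$, because
$$
\frac d{dt}\|\rho\|_4^4\le3\|K*\rho\|_\infty^2\|\rho\|_4^4,\qquad \|K*\rho\|_\infty\le\|K\|_{4/3}\|\rho\|_4 .
$$
Write $H=H(\rho|1)\ge0$ and $I=I(\rho|1)$, so that $H'=-I+\langle\nabla\rho\cdot K*\rho\rangle$.

\smallskip

4) In case (F), apply \eqref{pair} with $N=2$ and $\psi=\sqrt{\rho\otimes\rho}$. This gives $H'\le-(1-\delta_+/8)I+c$, so $\int_0^TI\,dt\le C$. By form-boundedness, $\|K*\rho\|_\infty^2\le\delta I/4+c$.

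\smallskip

5) In case (L) with $\kappa\ge0$, the free energy $H+\frac12\langle\rho\,U*\rho\rangle$ is nonincreasing. Choose $\kappa/2<a<d$. The Gibbs inequality gives $a(\log w)*\rho\le H+\log\langle w^a\rangle$. By \eqref{U}, the free energy is therefore at least $(1-\frac\kappa{2a})H-C$. Hence $H\le C$.

It follows that every ball of radius $2r$ has $\rho$-mass at most $C/\log(1/r)$. The proof of \eqref{local} with $q=1$ does not use Proposition \ref{prop}. Applying it with $g=\rho$ and $r$ small, we obtain $\|K*\rho\|_\infty\le\frac12\sqrt I+C$. Then $H'\le-I/4+C$. This bounds $\int_0^TI\,dt$, and hence $\int_0^T\|K*\rho\|_\infty^2dt$. \qed

\end{document}
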